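\documentclass[11pt]{article}
\usepackage{amsthm, amssymb, amsmath, amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def \Pm {\mathbb{P}}
\def \Em {\mathbb{E}}
\def \Rm {\mathbb{R}}
\def \Zm {\mathbb{Z}}
\def\G{\mathcal{G}}
\def\I{\mathcal{I}}
\def\W{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\flip}{\mathsf{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qandq}{\quad\text{ and }\quad}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\supp}{supp}

\title{On unique continuation for invariant measures and the ray transform of symmetric differentials on Anosov surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $U$ be an arbitrarily small open subset of a closed surface with Anosov geodesic flow. We prove that a reversible invariant measure is determined, on all the geodesics meeting $U$, by its projection to $U$. More precisely, if this projection has a density in $H^{1/2}_{\rm loc}(U)$, then the measure is a multiple of the Liouville measure over $U$. The exponent is sharp, and the projection may be replaced by any single fiberwise Fourier coefficient. The reason is that a singular invariant measure is microlocally singular at every transverse covector over its support.

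By duality, the ray transforms of symmetric differentials of one fixed order, supported in $U$, uniformly approximate those of all mean-zero continuous integrands of the same parity supported over $U$. It also follows that Laplace eigenfunctions, or closed geodesics, which equidistribute in one small disc equidistribute in the whole unit circle bundle.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed oriented surface, with unit circle bundle $\pi:SM\to M$ and geodesic flow $\varphi_t$. The ray transform of a function $f$ on $SM$ is the collection of its integrals
\begin{align*}
    If(\gamma) = \int_0^{L(\gamma)} f(\gamma(t),\dot\gamma(t))\ dt
\end{align*}
over the closed geodesics $\gamma$, where $L(\gamma)$ is the length. Symmetric tensors give rise to integrands which are finite sums of elements of the spaces $\Omega_k$, $k\in\Zm$, of smooth functions depending on the direction $\theta$ like $e^{ik\theta}$. The elements of $\Omega_k$ are the symmetric differentials of order $k$, and those of $\Omega_0$ are the functions on $M$.

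Injectivity of $I$ is by now well understood on surfaces. For simple surfaces with boundary it holds modulo potential tensors \cite{PSU13}, and reconstruction formulas are given in \cite{PU04} for functions and vector fields and in \cite{Monard14} for each $\Omega_k$. Recent preprints treat non-trapping surfaces with convex boundary and simple manifolds of any dimension \cite{TwoLocal,LensSurf}. For closed surfaces, injectivity goes back to \cite{GK80} in negative curvature, and it holds whenever the flow is Anosov \cite{PSU14,Guillarmou17}.

The transposed problem is much less understood. Weighted sums of closed geodesics, and their limits, are the invariant measures of the flow. The transpose of the ray transform of functions sends an invariant measure $\nu$ to its projection $\pi_*\nu$, which records where the geodesics are and forgets their directions. Can $\nu$ be recovered from $\pi_*\nu$, up to reversal of the geodesics? This question arose from the study of critical points of the topological entropy by Katok, Knieper and Weiss \cite{KKW91}. Flaminio answered it for positively curved two-spheres \cite{Flaminio92}, see also \cite{Sutton03}. On Anosov surfaces there is no linear inversion formula, since infinitely many independent even invariant distributions have zero projection \cite{PSU14,Guillarmou17}. The question is also central to quantum chaos, where the limits of the densities $|u_j|^2$ of eigenfunctions are projections of invariant measures \cite{RS94,DJN22}. The regularity of projections is studied in \cite{LL03,JJL05,HJJL12}: measures of large dimension have absolutely continuous projections, whose densities may have fractional derivatives.

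The closest earlier result is due to Han \cite{Han26}. If the geodesic flow of a surface is ergodic, then the Liouville measure is the only invariant probability measure whose projection is uniform on all of $M$. The proof extends the measure holomorphically in the fibers and applies ergodicity to the boundary values. It needs the projection on the whole surface, because otherwise these boundary values are not invariant.

\medskip
The present article shows that on an Anosov surface, an arbitrarily small open set $U$ is enough, and that this holds for all invariant measures. If $\nu$ is reversible and $\pi_*\nu$ has a density in $H^{1/2}_{\rm loc}(U)$, then $\nu$ is a multiple of the Liouville measure on the set of geodesics which meet $U$. The measure may be signed and need not be ergodic, so that two reversible invariant measures with the same projection to $U$ agree on that set. The same is true with the transpose of the ray transform over any $\Omega_k$ in place of $\pi_*$. In particular, a sequence of eigenfunctions is quantum uniquely ergodic as soon as it equidistributes in one disc, and the projection of a Gibbs measure other than the Liouville measure is rough in every disc.

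The proof is different from that of \cite{Han26}. By ellipticity of the ray transform, regularity of the projection makes the measure microlocally regular in a thin cone of transverse covectors. We then magnify the singular part of $\nu$ around a typical geodesic. The picture is close to a product of two measures on the line, one read in the far future of the geodesic and one in its far past, and the cone forbids certain pairs of frequencies for these two measures. A Hopf argument shows that forbidden pairs must occur, unless the visits to $U$ are synchronized with spectral gaps of the first measure. Beurling's gap theorem rules this out. Magnification along the dynamics is in the spirit of \cite{HS12}, and the product structure is related to that of \cite{BPS99}. The form of the Hopf argument comes from \cite{Babillot02,CHT16}, and the time change we use is Parry's synchronization \cite{Parry86}.

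\paragraph{Outline.} Section \ref{sec:SM} sets up notation and constructs charts on the space of geodesics in which the flow acts linearly. Section \ref{sec:main} states the unique continuation theorem (Thm \ref{thm:main}) and deduces it from its microlocal version (Thm \ref{thm:micro}). Section \ref{sec:blowup} describes invariant measures at small scales (Prop. \ref{prop:product}), and Section \ref{sec:proof} proves Theorem \ref{thm:micro}. Section \ref{sec:applications} contains the applications and discusses sharpness.

\section{The geometry of the unit circle bundle} \label{sec:SM}

Throughout, $(M,g)$ is a smooth, closed, connected and oriented surface whose geodesic flow is Anosov, for instance a surface of negative curvature. We write $X$ for the generator of the flow and $T(SM) = \Rm X\oplus E^s\oplus E^u$ for the Anosov splitting. The Liouville probability measure $\mu_L$ is ergodic. For $U\subset M$ we put $SU:=\pi^{-1}(U)$.

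\subsection{Invariant measures and their Fourier coefficients}

In isothermal coordinates, a point of $SM$ is a pair $(x,\theta)$, where $\theta$ is the angle with the first coordinate direction. Then $\Omega_k$ consists of the smooth functions which are locally of the form $\tilde f(x)e^{ik\theta}$. Let $\flip(x,\theta) = (x,\theta+\pi)$ be the antipodal map. A function or a measure has {\em parity} $(-1)^k$ if $\flip$ multiplies it by $(-1)^k$. Even measures are also called {\em reversible}.

An {\em invariant measure} is a finite complex Borel measure $\nu$ on $SM$ which is invariant under $\varphi_t$. Its even and odd parts are again invariant. Its $k$-th Fourier coefficient is the measure
\begin{align*}
    \nu_k := \pi_*(e^{-ik\theta}\nu)
\end{align*}
on the isothermal chart. A change of chart multiplies $\nu_k$ by a smooth unimodular function, so the vanishing and the Sobolev regularity of $\nu_k$ on an open subset of $M$ are well defined. We have $\nu_0 = \pi_*\nu$, and $\nu_k$ only depends on the part of $\nu$ of parity $(-1)^k$. By ergodicity, the Lebesgue decomposition of $\nu$ reads
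\begin{align}
    \nu = c\,\mu_L + \nu^s,
    \label{eq:lebesgue}
\end{align}
where $c$ is a constant and $\nu^s$ is invariant and singular with respect to $\mu_L$.

If $\Sigma\subset SM$ is a small smooth disc transverse to $X$, then $\nu = \nu_\Sigma\otimes dt$ in a flow box around $\Sigma$, for a measure $\nu_\Sigma$ on $\Sigma$. Identify $\Sigma$ with an open subset of $\Rm^2$. We say that $\nu_\Sigma$ is {\em microlocally $L^2$} at $(z_0,\zeta_0)\in T^*\Sigma\setminus 0$ if $\widehat{\vartheta\nu_\Sigma}$ is square integrable on an open cone containing $\zeta_0$, for some nonnegative $\vartheta\in C_0^\infty(\Sigma)$ equal to $1$ near $z_0$. This is the usual notion, and it does not depend on the coordinates.

\subsection{Linearizing charts on the space of geodesics}

Write $M = \Gamma\backslash\widetilde M$. The oriented geodesics of $\widetilde M$ form a smooth surface $\G$, with the $\Gamma$-invariant Liouville area form $\omega$. Let $\partial$ be the circle at infinity, and let $z^+,z^-\in\partial$ be the forward and backward endpoints of the geodesic through $z\in S\widetilde M$. We use two classical facts.
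\begin{itemize}
    \item The endpoints identify $\G$ with $\{(\xi,\eta)\in\partial\times\partial:\xi\ne\eta\}$, and the level sets of $z^+$ and $z^-$ are the weak stable and weak unstable leaves, respectively \cite{Ghys84}.
    \item The two weak foliations, and their tangent bundles, are of class $C^1$ \cite{HK90}.
\end{itemize}
Hence $\partial$ has a $\Gamma$-invariant $C^1$ structure for which the identification is a $C^1$ diffeomorphism. The bundle $E^s$ is $C^1$ as well, being the intersection of $\Rm X\oplus E^s$ with the contact distribution.

Choose $T_0$ so that $|d\varphi_{T_0}w|<|w|$ for $w\in E^s\setminus 0$, and set $\|w\| := \int_0^{T_0}|d\varphi_t w|\,dt$. For $w\in E^s(z)\setminus 0$ we get
\begin{align*}
    \frac{d}{dt}\log\|d\varphi_t w\| = -\lambda(\varphi_t z), \qquad \lambda(z) := \frac{|w|-|d\varphi_{T_0}w|}{\|w\|}.
\end{align*}
The function $\lambda$ is positive and $C^1$. We denote by $\psi_t$ the flow of $X/\lambda$. As a $C^1$ time change of $\varphi_t$, it is a transitive Anosov flow (see \cite{Parry86}).

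For $z\in S\widetilde M$, the differential of $z\mapsto z^-$ maps $E^s(z)$ isomorphically onto $T_{z^-}\partial$. Let $e_z\in T_{z^-}\partial$ be the positively oriented image of a vector with $\|w\|=1$. Then
\[ e_{\psi_t z} = e^t e_z. \]
Therefore $z\mapsto(z^+,e_z)$ is a $\Gamma$-equivariant homeomorphism onto the set of pairs $(\xi,e)$, with $e$ a positive tangent vector to $\partial$ at a point other than $\xi$. Define $e'_z\in T_{z^+}\partial$ by $\omega(e'_z,e_z)=1$, and put
\begin{align*}
    \ell^+_z(\xi) := \int_{z^+}^{\xi}\omega(\,\cdot\,,e_z), \qquad \ell^-_z(\eta) := \int_{z^-}^{\eta}\omega(e'_z,\,\cdot\,).
\end{align*}
The integrals are taken in $(\partial\setminus\{z^-\})\times\{z^-\}$ and $\{z^+\}\times(\partial\setminus\{z^+\})$, respectively. Both integrands are continuous and nowhere zero. Thus $\ell_z(\xi,\eta) := (\ell^+_z(\xi),\ell^-_z(\eta))$ is a $C^1$ chart of $\G$ centered at the geodesic of $z$. It depends continuously on $z$ in the $C^1_{\rm loc}$ topology, it is $\Gamma$-equivariant, and
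\begin{align}
    \ell^+_{\psi_t z} = e^{t}\,\ell^+_z, \qquad \ell^-_{\psi_t z} = e^{-t}\,\ell^-_z.
    \label{eq:scaling}
\end{align}
By compactness of $SM$, the images of all these charts contain a fixed square $[-\eps_0,\eps_0]^2$. By \eqref{eq:scaling} they contain every rectangle $[-A,A]\times[-A',A']$ with $AA'\le\eps_0^2$. In particular $\ell^\pm_z$ is a diffeomorphism from $\partial\setminus\{z^\mp\}$ onto $\Rm$.

For $s\in\Rm$, define $h_s z$ by $e_{h_s z} = e_z$ and $\ell^+_z((h_s z)^+) = s$. This is a continuous flow, which descends to $SM$ and satisfies
\begin{align}
    \psi_t\circ h_s = h_{e^t s}\circ\psi_t.
    \label{eq:horo}
\end{align}

\begin{lemma}\label{lem:minimal}
    Every orbit of $h_s$ is dense in $SM$.
\end{lemma}

\begin{proof}
    The weak unstable leaf of $z$ consists of the points $\psi_t h_s z$. By \eqref{eq:horo}, its strong unstable leaf for $\psi$ is the set of those with $t=0$. Plante's alternative \cite[Theorem 1.8]{Plante72} states that for a transitive $C^1$ Anosov flow, either all strong stable and unstable leaves are dense, or the flow is the suspension of an Anosov diffeomorphism. In the second case $SM$ would be a torus bundle over the circle. This is impossible, since $M$ has genus at least two and $\pi_1(SM)$ is not solvable.
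\end{proof}

\section{Unique continuation over $\Omega_k$} \label{sec:main}

Our main result is the following.

\begin{theorem}\label{thm:main}
    Let $(M,g)$ be an Anosov surface, $U\subset M$ a nonempty open set and $k\in\Zm$. Let $\nu$ be an invariant measure of parity $(-1)^k$ such that $\nu_k\in H^{1/2}_{\rm loc}(U)$. Then
    \begin{align*}
        \nu = c\,\mu_L + \nu^s,
    \end{align*}
    where $c$ is a constant and $\nu^s$ is carried by the geodesics which never enter $U$.

    In particular, two reversible invariant measures with the same projection to $U$ coincide on $\bigcup_{t\in\Rm}\varphi_t(SU)$.
\end{theorem}

It is a consequence of a statement about a single covector.

\begin{theorem}\label{thm:micro}
    Let $\nu$ be an invariant measure on an Anosov surface and $\Sigma$ a transverse disc. If $\nu_\Sigma$ is microlocally $L^2$ at one point $(z_0,\zeta_0)\in T^*\Sigma\setminus 0$, then $\nu^s$ vanishes in a neighborhood of $z_0$.
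\end{theorem}

In other words, the $L^2$ wave front set of $\nu_\Sigma$ consists of all the nonzero covectors over the support of its singular part. Sections \ref{sec:blowup} and \ref{sec:proof} are devoted to the proof.

\begin{proof}[Proof of Theorem \ref{thm:main}]
    Let $z_0 = (x_0,v_0)\in SU$, and let $\xi_0\ne0$ be a covector at $x_0$ with $\xi_0(v_0)=0$. Let $D\subset U$ be a small geodesic disc centered at $x_0$, which is strictly convex, has no conjugate points and lies in an isothermal chart. The geodesics crossing the interior of $D$ are parameterized by the inward vectors at $\partial D$. These form a transversal $S$ to the flow, on which $\nu$ induces a measure $\nu_S$. Let $\gamma_0\in S$ be the geodesic through $z_0$ and $\bar\gamma_0$ its reverse.

    For $f\in C_0^\infty(D^\circ)$, let $I_{-k}f\in C_0^\infty(S)$ be the ray transform of $fe^{-ik\theta}$ in $D$. Then $\int f\,d\nu_k = \int I_{-k}f\ d\nu_S$, that is, $\nu_k = I_{-k}^t\nu_S$ in $D^\circ$. Take $\kappa\in C_0^\infty(S)$ equal to $1$ near $\gamma_0$ and with small support, and let $\bar\kappa$ be its image under reversal. Reversal multiplies both $I_{-k}f$ and $\nu_S$ by $(-1)^k$, so
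    \begin{align*}
        \nu_k = 2\,I_{-k}^t(\kappa\nu_S) + I_{-k}^t\big((1-\kappa-\bar\kappa)\nu_S\big).
    \end{align*}
    The only geodesics conormal to $(x_0,\xi_0)$ are $\gamma_0$ and $\bar\gamma_0$. Hence the last term is microlocally smooth at $(x_0,\xi_0)$.

    We now use the following fact \cite[Theorem 3.2]{MSU15}. On a surface, near a geodesic without conjugate points, the ray transform with a smooth nonvanishing weight is an elliptic Fourier integral operator of order $-1/2$, associated with the graph of a canonical diffeomorphism. Since $I_{-k}^t(\kappa\nu_S)$ is microlocally $H^{1/2}$ at $(x_0,\xi_0)$, a microlocal parametrix shows that $\nu_S$ is microlocally $L^2$ at the corresponding covector over $\gamma_0$.

    By Theorem \ref{thm:micro} and invariance, $\nu^s$ vanishes near $z_0$. As $z_0\in SU$ is arbitrary, $\nu^s$ vanishes on $SU$, hence on $\bigcup_t\varphi_t(SU)$. For the last assertion, apply this with $k=0$ to the difference of the two measures. Its projection to $U$ is zero, which forces $c=0$.
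\end{proof}

\section{Invariant measures at small scales} \label{sec:blowup}

In this section and the next, $\nu$ is an invariant measure with $\nu^s\ne0$. The positive invariant measure $|\nu^s|$ lifts to $d\mu\,dt$ on $S\widetilde M$, where $\mu$ is a $\Gamma$-invariant Radon measure on $\G$, singular with respect to $\omega$. Let $\Pm$ be the probability measure on $SM$ proportional to $\lambda|\nu^s|$. It is invariant under $\psi_t$.

We always write $r = e^{-T}$. For families of functions on $SM$ indexed by $T\to\infty$, the notation $o_\Pm(1)$ means convergence to zero in probability, and $O_\Pm(1)$ means boundedness in probability. Both properties are preserved by composition with $\psi_{\pm T}$.

Fix a continuous function $\chi$ on $\Rm$ with $\one_{[-1/2,1/2]}\le\chi\le\one_{[-1,1]}$. For a bounded compactly supported function $F$ on $\Rm^2$ and small $r$, the magnification of $\mu$ at $z$ is described by
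\begin{align*}
    \langle F\rangle_{z,r} := \frac{\int F(\ell_z/r)\ d\mu}{\int(\chi\otimes\chi)(\ell_z/r)\ d\mu}.
\end{align*}
This is defined for $\Pm$-a.e. $z\in SM$ and does not depend on the lift of $z$. We denote by $D(y,r)$ the closed discs of $\Rm^2$.

\begin{lemma}\label{lem:doubling}
    \begin{itemize}
        \item[(i)] For every finite positive measure $\sigma$ on $\Rm^2$, $r>0$ and $R\ge1$,
            \begin{align*}
                \int\frac{\sigma(D(y,Rr))}{\sigma(D(y,r))}\ d\sigma(y)\le CR^2\sigma(\Rm^2).
            \end{align*}
        \item[(ii)] There are $C,\eps_1>0$ such that $\int\langle\one_{[-R,R]^2}\rangle_{z,r}\,d\Pm(z)\le CR^2$ whenever $R\ge1$ and $Rr\le\eps_1$.
    \end{itemize}
\end{lemma}

\begin{proof}
    Tile the plane by squares $Q$ of diameter $r$. For $y\in Q$ we have $Q\subset D(y,r)$, so the integral over $Q$ in (i) is at most the measure of the $Rr$-neighborhood of $Q$. Each point lies in at most $CR^2$ of these neighborhoods, which proves (i).

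    For (ii), cover $SM$ by finitely many flow boxes, and identify each transversal both with an open subset of $\Rm^2$ and with an open subset of $\G$. For $z$ in a box, let $y=y(z)$ be the point of the transversal on its orbit. Uniformly for $z$ in a compact part of the box,
    \begin{align}
        \ell_z(y') = L_z(y'-y) + o(|y'-y|),
        \label{eq:Lz}
    \end{align}
    where $L_z$ is an invertible matrix depending continuously on $z$. So the numerator of $\langle\one_{[-R,R]^2}\rangle_{z,r}$ is at most $\mu(D(y,CRr))$, and the denominator is at least $\mu(D(y,r/C))$. The claim follows from (i).
\end{proof}

\subsection{Leafwise measures}

Choose a continuous function $\rho>0$ on $\G$ with $\int\rho\,d\mu=1$. Disintegrating $\rho\mu$ over the second coordinate and dividing by $\rho$, we get
\begin{align*}
    d\mu(\xi,\eta) = d\mu_\eta(\xi)\ d\bar\mu(\eta),
\end{align*}
where $\bar\mu$ is a probability measure on $\partial$ and $\mu_\eta$ is a Radon measure on $\partial\setminus\{\eta\}$. For $\mu$-a.e. $(\xi,\eta)$, the point $\xi$ is in the support of $\mu_\eta$. Define $m^+_z$ to be the multiple of $(\ell^+_z)_*\mu_{z^-}$ for which $m^+_z(\chi)=1$. Define $m^-_z$ in the same way, exchanging the two coordinates.

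The measures $\mu_\eta$ are essentially unique up to scalars. Hence, after discarding a $\Gamma$-invariant null set of geodesics, $m^\pm_z$ depends only on the image of $z$ in $SM$. By \eqref{eq:scaling},
\begin{align}
    m^\pm_{\psi_t z}\ \text{ is proportional to the image of } m^\pm_z \text{ under } s\mapsto e^{\pm t}s.
    \label{eq:mscaling}
\end{align}
Fix a positive vector field $e_0$ on $\partial$ and write $e_z = e^\tau e_0(z^-)$. In the coordinates $(\xi,\eta,\tau)$ on $S\widetilde M$, the lift of $\Pm$ is a multiple of $d\mu_\eta(\xi)\,d\bar\mu(\eta)\,d\tau$, and the orbits of $h_s$ are the level sets of $(\eta,\tau)$. Fubini's theorem therefore gives, for a Borel set $Z\subset SM$:
\begin{align}
    \text{if } \Pm(Z)=1, \text{ then for } \Pm\text{-a.e. } z,\ h_s z\in Z \text{ for } m^+_z\text{-a.e. } s.
    \label{eq:fubini}
\end{align}

\subsection{Product structure}

\begin{proposition}\label{prop:product}
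    For all continuous compactly supported functions $p,q$ on $\Rm$,
    \begin{align}
        \langle p\otimes q\rangle_{z,r} = m^+_{\psi_T z}(p)\ m^-_{\psi_{-T}z}(q) + o_\Pm(1).
        \label{eq:product}
    \end{align}
    Moreover, $\int m^\pm_z([-R,R])\,d\Pm(z)\le CR^2$ for $R\ge1$. In particular $m^\pm_z$ is tempered for a.e. $z$.
\end{proposition}

\begin{proof}
    On a line, Lebesgue's differentiation theorem holds for every Radon measure and for arbitrary intervals containing the point. Hence for $\bar\mu$-a.e. $\eta$ and every $\Theta\in C_0(\partial\setminus\{\eta\})$ with compact support,
    \begin{align}
        \frac{1}{\bar\mu(J)}\int_J|\mu_{\eta'}(\Theta)-\mu_\eta(\Theta)|\ d\bar\mu(\eta')\to0 \quad\text{as the arc } J\ni\eta \text{ shrinks to } \eta.
        \label{eq:diff}
    \end{align}
    The null set can be taken independent of $\Theta$. Indeed, if $K,K'$ are disjoint closed arcs, then $\mu_{\eta'}(K)\le1/\min_{K\times K'}\rho$ for $\eta'\in K'$, so it suffices to treat a countable family of functions $\Theta$.

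    Suppose that $\supp q\subset[-R,R]$ with $R\ge1$. For small $\delta>0$, set
    \begin{align*}
        E_\delta(z) := \frac{\big|\int\big(p-m^+_z(p)\chi\big)(\ell^+_z)\ q(\ell^-_z/\delta)\ d\mu\big|}{\int\chi(\ell^+_z)\ \one_{[-R,R]}(\ell^-_z/\delta)\ d\mu}.
    \end{align*}
    Let $J = \{|\ell^-_z|\le R\delta\}$. The function $\Theta = (p-m^+_z(p)\chi)\circ\ell^+_z$ satisfies $\mu_{z^-}(\Theta)=0$, so by \eqref{eq:diff} the numerator is $o(\bar\mu(J))$. By \eqref{eq:diff} again, the denominator is asymptotic to $\mu_{z^-}(\chi\circ\ell^+_z)\,\bar\mu(J)$, and $\mu_{z^-}(\chi\circ\ell^+_z)>0$. Thus $E_\delta\to0$ almost everywhere as $\delta\to0$.

    We evaluate $E_\delta$ at $\psi_T z$, with $\delta=r^2$. By \eqref{eq:scaling}, $\ell^+_{\psi_T z} = \ell^+_z/r$ and $\ell^-_{\psi_T z}/\delta = \ell^-_z/r$. Therefore
    \begin{align*}
        \big|\langle p\otimes q\rangle_{z,r} - m^+_{\psi_T z}(p)\,\langle\chi\otimes q\rangle_{z,r}\big|\le E_{r^2}(\psi_T z)\ \langle\one_{[-R,R]^2}\rangle_{z,r},
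    \end{align*}
    and the right-hand side is $o_\Pm(1)$ by Lemma \ref{lem:doubling}. Exchanging the coordinates and reversing time, we obtain in the same way
    \[ \langle\chi\otimes q\rangle_{z,r} = m^-_{\psi_{-T}z}(q)+o_\Pm(1). \]
    Since $m^+_{\psi_T z}(p) = O_\Pm(1)$, this proves \eqref{eq:product}.

    Finally, take $\one_{[-R,R]}\le p\le\one_{[-2R,2R]}$ and $q=\chi$. By \eqref{eq:product}, $\langle p\otimes\chi\rangle_{\psi_{-T}z,r}$ converges to $m^+_z(p)$ in probability. Lemma \ref{lem:doubling} and Fatou's lemma give $\int m^+_z(p)\,d\Pm\le CR^2$. The case of $m^-_z$ is symmetric.
\end{proof}

\subsection{Spectra}

For a positive tempered measure $m$ on $\Rm$, let $\spec(m) := \supp\widehat m\cap(0,\infty)$. Note that $\supp\widehat m$ is symmetric. By \eqref{eq:mscaling},
\begin{align}
    \spec(m^\pm_{\psi_t z}) = e^{\mp t}\spec(m^\pm_z).
    \label{eq:spscaling}
\end{align}
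For a nonempty open interval $J\subset(0,\infty)$, we define
\begin{align*}
    A^\pm(J) := \{z\in SM:\ \spec(m^\pm_z)\cap J\ne\emptyset\}.
\end{align*}
These sets are measurable, since countably many test functions suffice to define them. Let $\I$ be the $\sigma$-algebra of sets which are $\psi_t$-invariant modulo $\Pm$-null sets.

\begin{lemma}\label{lem:active}
    For every $J$, we have $\Pm(A^\pm(J)\,|\,\I)>0$ almost everywhere.
\end{lemma}

\begin{proof}
    We treat $A^+(J)$, and first show that $\spec(m^+_z)\ne\emptyset$ for a.e. $z$.

    Whether a geodesic equidistributes in the future with respect to $\mu_L$ depends only on its forward endpoint. Let $E\subset\partial$ be the set of endpoints for which it does. Since $\mu_L$ is ergodic, $E$ has full Lebesgue measure. By Birkhoff's theorem, the restriction of $|\nu^s|$ to $\{z^+\in E\}$ is a multiple of $\mu_L$, hence zero. So $\mu_\eta(E)=0$ for $\bar\mu$-a.e. $\eta$, and $m^+_z$ is singular for a.e. $z$. On the other hand, if $\spec(m^+_z)$ is empty, then $m^+_z$ has a polynomial density. This proves the claim.

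    By \eqref{eq:spscaling}, the sets $\psi_t(A^+(J))$ with $t$ rational therefore cover $SM$ up to a null set. Each of them meets the invariant set $\{\Pm(A^+(J)|\I)=0\}$ in a null set, so the latter is null.
\end{proof}

\section{Microlocal regularity at one covector} \label{sec:proof}

\subsection{Forbidden pairs of frequencies}

\begin{proposition}\label{prop:forbidden}
    Suppose that $\nu_\Sigma$ is microlocally $L^2$ at $(z_0,\zeta_0)$. Then there are an open neighborhood $B$ of $z_0$ in $SM$ and open intervals $J^\pm\subset(0,\infty)$ such that, with $A^\pm := A^\pm(J^\pm)$,
    \begin{align}
        \lim_{T\to\infty}\Pm\big\{z\in B:\ \psi_T z\in A^+,\ \psi_{-T}z\in A^-\big\} = 0.
        \label{eq:forbidden}
    \end{align}
\end{proposition}

\begin{proof}
    We identify $\Sigma$ with open subsets of $\Rm^2$ and of $\G$, and use $y=y(z)$ and $L_z$ from \eqref{eq:Lz}. On $\Sigma$ we have $\nu^s_\Sigma = \epsilon\mu$, with $|\epsilon|=1$. The Liouville part of $\nu_\Sigma$ is smooth. So there are a cutoff $\vartheta\ge0$ equal to $1$ near $z_0$, an open cone $\mathcal{C}\ni\zeta_0$ and a function $u\in L^2(\Rm^2)$ such that
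    \begin{align*}
        \widehat{\epsilon\sigma} = \widehat u\quad\text{on }\mathcal{C}, \qquad\text{where }\sigma := \vartheta\mu.
    \end{align*}
    Since $\mathcal{C}$ is open, we can choose bounded open intervals $K^\pm$, whose closures avoid $0$, and a small neighborhood $B$ of $z_0$, so that the transpose of $L_z$ maps $K^+\times K^-$ into $\mathcal{C}$ for all $z\in B$. We also require that $\vartheta=1$ near the closure of $y(B)$. Put $J^\pm := \{|s|:s\in K^\pm\}$. The image of $\Pm|_B$ under $y$ is bounded by a multiple of $\sigma$.

    For $\alpha^\pm\in C_0^\infty(K^\pm)$, consider the Schwartz functions
    \begin{align*}
        p(a) = \int e^{-ias}\alpha^+(s)\,ds, \qquad q(b) = \int e^{-ibs}\alpha^-(s)\,ds, \qquad F = p\otimes q.
    \end{align*}
    For a function $H$ on $\Rm^2$, write $H_{z,r}(y') := H(L_z(y'-y)/r)$. Set $N_r := \sigma(D(y,r))$ and
    \begin{align*}
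        W_r := \sum_{j\ge0}2^{-3j}\,\frac{\sigma(D(y,2^jr))}{N_r}\ \ge 1.
    \end{align*}
    By Lemma \ref{lem:doubling}(i), $W_r = O_\Pm(1)$. Here and until the end of the proof, such statements are meant on $B$.
    \medskip

    \noindent{\bf Step 1: $\int F_{z,r}\,d\sigma = N_r\,o_\Pm(1)$.} The function $F_{z,r}$ is a superposition of exponentials $e^{-iy'\cdot\zeta}$ with $\zeta\in\mathcal{C}$. Hence $\int F_{z,r}\,\epsilon\,d\sigma = \int F_{z,r}\,u\,dy'$, which we rewrite as
    \begin{align*}
        \epsilon(y)\int F_{z,r}\ d\sigma = \int F_{z,r}\ d\beta_y, \qquad d\beta_y(y') := u(y')\,dy' + (\epsilon(y)-\epsilon(y'))\,d\sigma(y').
    \end{align*}
    The measure $\sigma$ is singular. By the differentiation theorem for Radon measures \cite[Ch. 2]{Mattila95}, for $\sigma$-a.e. $y$ we have
    \begin{align*}
        |\beta_y|(D(y,s)) = o\big(\sigma(D(y,s))\big) \qandq s^2 = o\big(\sigma(D(y,s))\big) \qquad\text{as } s\to0.
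    \end{align*}
    We also have $|\beta_y|(D(y,s))\le C(1+s)$ for all $s$, and $|F_{z,r}|\le C\sum_{j\ge0}2^{-4j}\one_{D(y,2^jr)}$. Given $\delta>0$, choose $s_0=s_0(y,\delta)$ so that $|\beta_y|(D(y,s))\le\delta\,\sigma(D(y,s))$ for $s\le s_0$. Splitting the sum according to whether $2^jr\le s_0$, we find
    \begin{align*}
        \Big|\int F_{z,r}\ d\sigma\Big|\le C\delta\,W_rN_r + C(s_0)\,r^4.
    \end{align*}
    As $r^4=o(N_r)$, the quotient $\int F_{z,r}\,d\sigma/(W_rN_r)$ tends to zero almost everywhere. This proves Step 1.
    \medskip

    \noindent{\bf Step 2: $m^+_{\psi_T z}(p)\,m^-_{\psi_{-T}z}(q) = o_\Pm(1)$.} For $R\ge1$, let $p^R := \chi(\cdot/R)\,p$, $q^R := \chi(\cdot/R)\,q$ and $F^R := p^R\otimes q^R$. Then $|F-F^R|(w)\le CR^{-1}(1+|w|)^{-3}$, so
    \begin{align*}
        \int|(F-F^R)_{z,r}|\ d\sigma\le CR^{-1}W_rN_r.
    \end{align*}
    For fixed $R$, \eqref{eq:Lz} shows that $F^R(\ell_z/r)-F^R_{z,r}$ tends to zero uniformly and is supported in $D(y,CRr)$. By Lemma \ref{lem:doubling}(i), its integral against $\sigma$ is $N_r\,o_\Pm(1)$. The denominator of $\langle\,\cdot\,\rangle_{z,r}$ is at least $N_{r/C}$, and $N_r/N_{r/C} = O_\Pm(1)$. Combining these facts with Step 1 and Proposition \ref{prop:product}, we get for each fixed $R$
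    \begin{align*}
        \big|m^+_{\psi_T z}(p^R)\ m^-_{\psi_{-T}z}(q^R)\big|\le R^{-1}Y_r + o_\Pm(1),
    \end{align*}
    where $Y_r := CW_rN_r/N_{r/C}$ is $O_\Pm(1)$ and does not depend on $R$. By the growth bound in Proposition \ref{prop:product}, $m^+_z(p^R)\to m^+_z(p)$ and $m^-_z(q^R)\to m^-_z(q)$ in $L^1(\Pm)$ as $R\to\infty$. Since $\psi_{\pm T}$ preserve $\Pm$, letting first $T$ and then $R$ tend to infinity proves Step 2.
    \medskip

    \noindent{\bf Step 3: conclusion.} We have $m^+_z(p) = \langle\widehat{m^+_z},\alpha^+\rangle$, and likewise for $q$. Let $\alpha^\pm$ range over countable dense families, giving functions $p_i$ and $q_i$. Then $A^+$ and $A^-$ are the increasing unions of the sets
    \begin{align*}
        A^+_n := \big\{\max_{i\le n}|m^+_z(p_i)|>1/n\big\}, \qquad A^-_n := \big\{\max_{i\le n}|m^-_z(q_i)|>1/n\big\}.
    \end{align*}
    By Step 2, \eqref{eq:forbidden} holds with $A^\pm_n$ in place of $A^\pm$. This replacement changes the probability in \eqref{eq:forbidden} by at most $\Pm(A^+\setminus A^+_n)+\Pm(A^-\setminus A^-_n)$, uniformly in $T$. We conclude by letting $n\to\infty$.
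\end{proof}

\subsection{A Hopf argument at three times}

Let $\W$ be the family of Borel sets $N\subset SM$ with the following property: there is a set $Z$ of full $\Pm$-measure such that $\one_N(z)=\one_N(z')$ whenever $z,z'\in Z$ are on the same orbit of $h_s$. This is a $\sigma$-algebra, and by \eqref{eq:horo} it is invariant under $\psi_t$. A function is $\W$-measurable if and only if, outside a null set, it is constant on each orbit of $h_s$.

\begin{lemma}\label{lem:hopf}
    Let $f_1,f_2\in L^\infty(\Pm)$, let $c_n$ be uniformly bounded $\W$-measurable functions, and let $t_n,t'_n\to+\infty$. Then every weak limit in $L^2(\Pm)$ of a subsequence of
    \[ c_n\,(f_1\circ\psi_{-t_n})\,(f_2\circ\psi_{-t'_n}) \]
    is $\W$-measurable. In particular $\I\subset\W$.
\end{lemma}

\begin{proof}
    Approximating $f_1,f_2$ in $L^2$ by continuous functions with the same bounds changes the products by an amount which is small in $L^2$, uniformly in $n$. Since $L^2(\W)$ is closed, we may assume that $f_1,f_2$ are continuous.

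    By the Banach--Saks theorem, the weak limit is the almost everywhere limit of a sequence of Ces\`aro means of a subsequence of the products. By \eqref{eq:horo}, the distance between $\psi_{-t}z$ and $\psi_{-t}h_sz$ tends to zero as $t\to+\infty$. Outside a fixed null set, the values of the products at $z$ and at $h_sz$ therefore differ by $o(1)$, and the limit takes the same value at both points. The last assertion is the case where $f_1$ is invariant and $c_n=f_2=1$.
\end{proof}

\begin{lemma}\label{lem:triple}
    Let $A^+,A^-,B$ be measurable sets satisfying \eqref{eq:forbidden}, and let $\mathcal{O}\in\I$ be such that $\Pm(B|\W)>0$ almost everywhere on $\mathcal{O}$. Then
    \begin{align*}
        \int_{\mathcal{O}}\Pm(A^+|\I)\ \Pm(A^-|\I)\ d\Pm = 0.
    \end{align*}
\end{lemma}

\begin{proof}
    Put $a := \Pm(A^+|\W)$ and $b := \Pm(B|\W)$. The functions $\one_{A^+}-a$ and $\one_B-b$ are orthogonal to $L^2(\W)$, and $a\circ\psi_T$ is $\W$-measurable. Using Lemma \ref{lem:hopf} twice, we see that the probability in \eqref{eq:forbidden} equals
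    \begin{align*}
        \int\one_{A^+}\,(\one_B\circ\psi_{-T})\,(\one_{A^-}\circ\psi_{-2T})\ d\Pm &= \int a\,(\one_B\circ\psi_{-T})\,(\one_{A^-}\circ\psi_{-2T})\ d\Pm + o(1) \\
        &= \int\one_B\,(a\circ\psi_T)\,(\one_{A^-}\circ\psi_{-T})\ d\Pm + o(1) \\
        &= \int b\,(a\circ\psi_T)\,(\one_{A^-}\circ\psi_{-T})\ d\Pm + o(1).
    \end{align*}
    So the last integral tends to zero. All its factors lie between $0$ and $1$, and $b>0$ on $\mathcal{O}$. Restricting to $\mathcal{O}\cap\{b\ge\delta\}$ and letting $\delta\to0$, we get
    \begin{align*}
        \int_{\mathcal{O}}(a\circ\psi_{2T})\,\one_{A^-}\ d\Pm = \int_{\mathcal{O}}(a\circ\psi_T)\,(\one_{A^-}\circ\psi_{-T})\ d\Pm\to0.
    \end{align*}
    We average over $T$ and apply the mean ergodic theorem. Since $\I\subset\W$, we have $\Em(a|\I) = \Pm(A^+|\I)$, and the lemma follows.
\end{proof}

\subsection{Spectral gaps and end of the proof}

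Recall the following theorem of Beurling.

\begin{theorem}[{\cite[Ch. VII, A.2]{Koosis88}}]\label{thm:beurling}
    Let $(a_j,b_j)\subset(0,\infty)$ be disjoint intervals tending to infinity, with $\sum_j\big((b_j-a_j)/a_j\big)^2=\infty$. If a finite complex measure on $\Rm$ vanishes on all of them, and its Fourier transform vanishes on an interval of positive length, then the measure is zero.
\end{theorem}

\begin{lemma}\label{lem:gaps}
    Let $m\ne0$ be a positive tempered measure on $\Rm$. Suppose that $\widehat m$ vanishes on $e^{t_j}J$ for a nonempty open interval $J\subset(0,\infty)$ and a sequence $t_j\to+\infty$. Then $\supp m=\Rm$.
\end{lemma}

\begin{proof}
    We may assume that $\overline J$ is a compact subset of $(0,\infty)$ and that the intervals $e^{t_j}J$ are disjoint. Suppose that $m$ vanishes on an interval. Let $\kappa\in C_0^\infty(\Rm)$ be nonnegative, nonzero and of small support. Let $\Theta\ne0$ be a Schwartz function with $\supp\widehat\Theta\subset[-1,1]$.

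    Then $w := \Theta\cdot(m*\kappa)$ is a Schwartz function which vanishes on an interval. Its Fourier transform vanishes on the intervals $e^{t_j}J$ shortened by $1$ at each end, and for large $j$ these have relative length bounded from below. Theorem \ref{thm:beurling}, applied to $\widehat w(s)\,ds$, gives $w=0$. The zeros of $\Theta$ are isolated, so $m*\kappa=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:micro}]
    We may assume that $\nu^s\ne0$. Let $B$ and $A^\pm = A^\pm(J^\pm)$ be given by Proposition \ref{prop:forbidden}. We must show that $\Pm(B)=0$. Suppose not, so that the invariant set $\mathcal{O} := \{\Pm(B|\I)>0\}$ has positive measure.
    \medskip

    \noindent{\bf The measures $m^+_z$ have full support on $\mathcal{O}$.} Let $\mathcal{O}_1 := \mathcal{O}\cap\{\Pm(A^+|\I)=1\}$. This set is invariant and contained in $A^+$ up to a null set. So \eqref{eq:forbidden} gives $\int_{\mathcal{O}_1}\one_B\,(\one_{A^-}\circ\psi_{-T})\,d\Pm\to0$, and by the mean ergodic theorem
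    \begin{align*}
        \int_{\mathcal{O}_1}\Pm(B|\I)\ \Pm(A^-|\I)\ d\Pm = 0.
    \end{align*}
    The integrand is positive by Lemma \ref{lem:active}, hence $\Pm(\mathcal{O}_1)=0$. By Birkhoff's theorem, for a.e. $z\in\mathcal{O}$ there are times $t_j\to+\infty$ with $\psi_{t_j}z\notin A^+$. By \eqref{eq:spscaling}, this means that $\widehat{m^+_z}$ vanishes on $e^{t_j}J^+$. Lemma \ref{lem:gaps} then gives $\supp m^+_z=\Rm$.
    \medskip

    \noindent{\bf We have $\Pm(B|\W)>0$ on $\mathcal{O}$.} Let $N := \{\Pm(B|\W)=0\}$. Then $N\in\W$ and $\Pm(N\cap B)=0$. Choose a Borel set $Z$ of full measure as in the definition of $\W$, and disjoint from $N\cap B$.

    Suppose that $\Pm(N\cap\mathcal{O})>0$. By \eqref{eq:fubini} and the previous step, there is $z\in N\cap Z$ such that $m^+_z$ has full support and $h_sz\in Z$ for $m^+_z$-a.e. $s$. The open set $\{s:h_sz\in B\}$ is nonempty by Lemma \ref{lem:minimal}. So it contains some $s$ with $h_sz\in Z$. Then $h_sz\in N\cap B\cap Z$, which is impossible. Hence $\Pm(N\cap\mathcal{O})=0$.
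    \medskip

    Lemma \ref{lem:triple} now applies and gives $\int_{\mathcal{O}}\Pm(A^+|\I)\,\Pm(A^-|\I)\,d\Pm=0$. This contradicts Lemma \ref{lem:active}. Therefore $|\nu^s|(B)=0$.
\end{proof}

\section{Applications} \label{sec:applications}

In this section, $U$ is any nonempty open subset of the Anosov surface $(M,g)$.

\subsection{The range of the ray transform over $\Omega_k$}

\begin{corollary}\label{cor:range}
    Let $k\in\Zm$, and let $F$ be a continuous function of parity $(-1)^k$ with compact support in $SU$. If $k$ is even and nonzero, assume that $\int F\,d\mu_L=0$. Then for every $\eps>0$ there are $f\in\Omega_k$ with compact support in $SU$ and $u\in C^\infty(SM)$ such that $\|F-f-Xu\|_\infty\le\eps$. In particular,
    \begin{align*}
        |IF(\gamma)-If(\gamma)|\le\eps\,L(\gamma) \qquad\text{for every closed geodesic }\gamma.
    \end{align*}
\end{corollary}

\begin{proof}
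    By the Hahn--Banach theorem, it is enough to show that $\int F\,d\nu=0$ for every measure $\nu$ which annihilates all such $f$ and all $Xu$. Such a measure is invariant and satisfies $\nu_{-k}=0$ on $U$. We may replace it by its part of parity $(-1)^k$. Theorem \ref{thm:main} then gives $\nu=c\mu_L$ on $SU$. If $k=0$, then $c=0$ because $\nu_0=0$ on $U$. If $k\ne0$, then $\int F\,d\mu_L=0$, by parity or by assumption.
\end{proof}

For example, functions on $M$ approximate the ray transform of every tensor of even order in this sense. This fails in the smooth topology, where the fiberwise holomorphic invariant distributions of \cite{PSU14,Guillarmou17} are obstructions. Theorem \ref{thm:main} shows that none of these obstructions is a measure.

\subsection{Equidistribution from one disc}

\begin{corollary}\label{cor:equi}
    An invariant probability measure $\nu$ with $\pi_*\nu=\pi_*\mu_L$ on $U$ is equal to $\mu_L$. Consequently:
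    \begin{itemize}
        \item[(i)] Let $u_j$ be $L^2$-normalized Laplace eigenfunctions with eigenvalues tending to infinity. Suppose that
            \begin{align*}
                \int_M f\,|u_j|^2\ dM\to\frac{1}{{\rm Area}(M)}\int_M f\ dM \qquad\text{for all } f\in C_0^\infty(U).
            \end{align*}
            Then $(Au_j,u_j)\to\int_{SM}\sigma_A\,d\mu_L$ for every classical pseudodifferential operator $A$ of order zero, with principal symbol $\sigma_A$.
        \item[(ii)] Let $\gamma_j$ be closed geodesics, or geodesic segments with lengths tending to infinity. If the averages over $\gamma_j$ of every $f\in C_0^\infty(U)$ converge to the mean of $f$ over $M$, then the $\gamma_j$ equidistribute in $SM$.
    \end{itemize}
\end{corollary}

\begin{proof}
    The reversible measure $\bar\nu = (\nu+\flip_*\nu)/2$ has the same projection as $\nu$. By Theorem \ref{thm:main}, $\bar\nu = c\mu_L+\bar\nu^s$, where $\bar\nu^s\ge0$ vanishes on $SU$. Comparing projections on $U$ gives $c=1$, and comparing total masses gives $\bar\nu^s=0$. So $\nu\le2\mu_L$, and $\nu=\mu_L$ by ergodicity.

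    In (i), every subsequence has a further subsequence along which $(Au_j,u_j)\to\int\sigma_A\,d\nu$ for all $A$, where $\nu$ is an invariant probability measure \cite[Ch. 5]{Zworski12}. The assumption says that $\pi_*\nu=\pi_*\mu_L$ on $U$, so $\nu=\mu_L$. In (ii), we argue in the same way with the weak limits of the normalized length measures.
\end{proof}

Thus, on any given Anosov surface, the quantum unique ergodicity conjecture of \cite{RS94} is equivalent to its version in configuration space for a single disc.

\begin{corollary}\label{cor:rough}
    If $\nu\ne\mu_L$ is an ergodic invariant probability measure with full support, then $\pi_*\nu\notin H^{1/2}_{\rm loc}(U)$. In particular, if $g$ has negative curvature and the projection of the measure of maximal entropy has a smooth density on some open set, then the curvature is constant.
\end{corollary}

\begin{proof}
    The measure $\nu+\flip_*\nu$ is singular and has full support, so the first claim follows from Theorem \ref{thm:main}. The measure of maximal entropy is ergodic and has full support. In negative curvature it equals $\mu_L$ only if the curvature is constant \cite{Katok82}.
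\end{proof}

\subsection{Concluding comments}

\begin{itemize}
    \item[$(i)$] The exponent $1/2$ cannot be lowered, even for $U=M$. Let $F$ be a smooth function with $|F|\le1$ which is not cohomologous to a constant for $\psi_t$. The equilibrium states of $\eps F$ for $\psi_t$ are ergodic, have full support and are pairwise distinct \cite{BR75}. By the formulas of Pesin and Abramov, $\psi_t$ has entropy $1$ for its smooth invariant measure, so the pressure of $\eps F$ is at least $1-\eps$. By \eqref{eq:scaling} and the Gibbs property, the corresponding measure on $\G$ gives mass at most $Cr^{2-4\eps}$ to the squares $\{|\ell^\pm_z|\le r\}$. It therefore lies in $H^{-3\eps}_{\rm loc}$. The transpose of the ray transform gains half a derivative, so the projection of the corresponding $\varphi_t$-invariant measure is in $H^{1/2-3\eps}(M)$.

    \item[$(ii)$] The other restrictions in Theorem \ref{thm:main} are also needed. The difference of a closed geodesic and its reverse has zero projection, and nothing can be said about geodesics which avoid $U$. On a flat torus, the uniform measures on the sets $\{\theta=\theta_0 \bmod \pi\}$ all have the same projection.

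    \item[$(iii)$] Hyperbolicity alone does not give Theorem \ref{thm:micro}. Let $A\in SL(2,\Zm)$ have large trace and let $n\in\Zm^2\setminus 0$. The Riesz product $\prod_{j\in\Zm}\big(1+\cos(2\pi\,n\cdot A^jx)\big)$ is a singular $A$-invariant measure on the torus whose frequencies avoid an open cone. The analogue of Theorem \ref{thm:micro} therefore fails for the suspension of $A$ with constant roof. This is why Lemma \ref{lem:minimal} is needed.

    \item[$(iv)$] The proof is not quantitative. It would be interesting to know how large $f$ must be in Corollary \ref{cor:range}, and whether a rate of equidistribution in $U$ gives a rate in $SM$. Corollary \ref{cor:equi} reduces quantum unique ergodicity to a local statement, but does not prove that statement.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{Babillot02} M. Babillot, {\em On the mixing property for hyperbolic systems}, Israel J. Math., 129 (2002).

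\bibitem{BPS99} L. Barreira, Ya. Pesin and J. Schmeling, {\em Dimension and product structure of hyperbolic measures}, Ann. of Math., 149 (1999).

\bibitem{BR75} R. Bowen and D. Ruelle, {\em The ergodic theory of Axiom A flows}, Invent. Math., 29 (1975).

\bibitem{CHT16} Y. Coud\`ene, B. Hasselblatt and S. Troubetzkoy, {\em Multiple mixing from weak hyperbolicity by the Hopf argument}, Stoch. Dyn., 16 (2016).

\bibitem{DJN22} S. Dyatlov, L. Jin and S. Nonnenmacher, {\em Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc., 35 (2022).

\bibitem{Flaminio92} L. Flaminio, {\em Une remarque sur les distributions invariantes par les flots g\'eod\'esiques des surfaces}, C. R. Acad. Sci. Paris S\'er. I Math., 315 (1992).

\bibitem{Ghys84} \'E. Ghys, {\em Flots d'Anosov sur les 3-vari\'et\'es fibr\'ees en cercles}, Ergodic Theory Dynam. Systems, 4 (1984).

\bibitem{Guillarmou17} C. Guillarmou, {\em Invariant distributions and X-ray transform for Anosov flows}, J. Differential Geom., 105 (2017).

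\bibitem{GK80} V. Guillemin and D. Kazhdan, {\em Some inverse spectral results for negatively curved 2-manifolds}, Topology, 19 (1980).

\bibitem{Han26} X. Han, {\em Invariant measures with uniform projection on surfaces and billiards}, arXiv:2611.18817.

\bibitem{HS12} M. Hochman and P. Shmerkin, {\em Local entropy averages and projections of fractal measures}, Ann. of Math., 175 (2012).

\bibitem{HJJL12} R. Hovila, E. J\"arvenp\"a\"a, M. J\"arvenp\"a\"a and F. Ledrappier, {\em Singularity of projections of 2-dimensional measures invariant under the geodesic flow}, Comm. Math. Phys., 312 (2012).

\bibitem{HK90} S. Hurder and A. Katok, {\em Differentiability, rigidity and Godbillon--Vey classes for Anosov flows}, Publ. Math. IH\'ES, 72 (1990).

\bibitem{JJL05} E. J\"arvenp\"a\"a, M. J\"arvenp\"a\"a and M. Leikas, {\em (Non)regularity of projections of measures invariant under geodesic flow}, Comm. Math. Phys., 254 (2005).

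\bibitem{Katok82} A. Katok, {\em Entropy and closed geodesics}, Ergodic Theory Dynam. Systems, 2 (1982).

\bibitem{KKW91} A. Katok, G. Knieper and H. Weiss, {\em Formulas for the derivative and critical points of topological entropy for Anosov and geodesic flows}, Comm. Math. Phys., 138 (1991).

\bibitem{Koosis88} P. Koosis, {\em The Logarithmic Integral I}, Cambridge University Press, 1988.

\bibitem{LL03} F. Ledrappier and E. Lindenstrauss, {\em On the projections of measures invariant under the geodesic flow}, Int. Math. Res. Not., (2003).

\bibitem{Mattila95} P. Mattila, {\em Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{Monard14} F. Monard, {\em On reconstruction formulas for the ray transform acting on symmetric differentials on surfaces}, Inverse Problems, 30 (2014); arXiv:1311.6167.

\bibitem{MSU15} F. Monard, P. Stefanov and G. Uhlmann, {\em The geodesic ray transform on Riemannian surfaces with conjugate points}, Comm. Math. Phys., 337 (2015); arXiv:1402.5559.

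\bibitem{Parry86} W. Parry, {\em Synchronisation of canonical measures for hyperbolic attractors}, Comm. Math. Phys., 106 (1986).

\bibitem{PSU13} G. P. Paternain, M. Salo and G. Uhlmann, {\em Tensor tomography on surfaces}, Invent. Math., 193 (2013).

\bibitem{PSU14} G. P. Paternain, M. Salo and G. Uhlmann, {\em Spectral rigidity and invariant distributions on Anosov surfaces}, J. Differential Geom., 98 (2014).

\bibitem{PU04} L. Pestov and G. Uhlmann, {\em On characterization of the range and inversion formulas for the geodesic X-ray transform}, Int. Math. Res. Not., (2004).

\bibitem{Plante72} J. F. Plante, {\em Anosov flows}, Amer. J. Math., 94 (1972).

\bibitem{RS94} Z. Rudnick and P. Sarnak, {\em The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys., 161 (1994).

\bibitem{Sutton03} C. J. Sutton, {\em Measures invariant under the geodesic flow and their projections}, arXiv:math/0302072.

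\bibitem{Zworski12} M. Zworski, {\em Semiclassical Analysis}, American Mathematical Society, 2012.

\bibitem{TwoLocal} {\em Tensor tomography from two local theorems}, preprint, arXiv:2612.35865.

\bibitem{LensSurf} {\em Local and global lens rigidity and tensor tomography on Riemannian surfaces}, preprint, arXiv:2612.40316.

\end{thebibliography}

\end{document}
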